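\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[margin=1.3in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}

\title[Asymptotic stability in the double sine-Gordon model]{Asymptotic stability of the kinks with an internal mode in the double sine-Gordon model}
\author{Claude}
\date{Autonomous unpublished manuscript}

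\begin{document}

\begin{abstract}
The double sine-Gordon equation with coupling $\eta$ has two families of kinks that carry an internal mode: the small kinks ($\eta<-\frac14$) and the $4\pi$-kinks ($\eta>0$). Chen, Li, and Yang recently proved asymptotic stability of the $4\pi$-kink for sufficiently small $\eta$. We prove asymptotic stability in the energy space, without symmetry and at any speed, for every small kink, for the $4\pi$-kink whenever $0<\eta\le1$, and for the $4\pi$-kink at all $\eta>1$ outside a locally finite set. As $\eta\to\infty$, this requires Fermi golden rules of arbitrarily high order. We verify them without numerical computation, by a positivity argument for the second harmonic and by an induction across thresholds for the higher ones.
\end{abstract}
\maketitle

\section{Introduction}

The double sine-Gordon model is a standard non-integrable relative of the sine-Gordon equation, with applications to spin chains, superfluid helium, and nonlinear optics; see \cite{CPS}, where the field is twice ours. In one space dimension it reads
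\begin{equation}\label{e:main}
\partial_t^2\phi-\partial_x^2\phi+W'(\phi)=0,\qquad W(\phi)=\cos\phi+\eta(1-\cos2\phi)+\text{const},
\end{equation}
where $\eta\in\R$ and the constant is such that $\min W=0$. The flow conserves the energy and the momentum
\[E=\int\left(\tfrac12(\partial_t\phi)^2+\tfrac12(\partial_x\phi)^2+W(\phi)\right)\dd x,\qquad \cP=\int\partial_t\phi\,\partial_x\phi\dd x.\]

A \emph{kink} is an increasing stationary solution $H$ joining two consecutive zeros of $W$. For $\eta>-\frac14$ there is one kink up to symmetries, traditionally called the \emph{$4\pi$-kink}. For $\eta<-\frac14$ there are two: the \emph{large kink}, which passes through $\phi=0$, and the \emph{small kink}, which passes through $\phi=\pi$. For $|v|<1$ and $\gamma=(1-v^2)^{-1/2}$, let $\mathbf H_v=(H(\gamma x),-v\gamma H'(\gamma x))$ be the data of the kink moving at speed $v$. As in \cite{KMMV}, we call $H$ \emph{asymptotically stable} if the following holds for every $v_0\in(-1,1)$. For each solution whose data are close enough to $\mathbf H_{v_0}$ in $H^1\times L^2$, there are $v_\pm\in(-1,1)$ and a $C^1$ function $y$, with $\dot y(t)\to v_\pm$ as $t\to\pm\infty$, such that
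\[\lim_{t\to\pm\infty}\|(\phi,\partial_t\phi)(t,\cdot+y(t))-\mathbf H_{v_\pm}\|_{H^1(I)\times L^2(I)}=0\]
for every bounded interval $I$.

Kowalczyk, Martel, Mu\~noz, and Van Den Bosch \cite{KMMV} found a repulsivity criterion that gives asymptotic stability of the large kink, and of the $4\pi$-kink for $-\frac14<\eta<0$. At $\eta=0$ the property fails, because the sine-Gordon equation has exact wobbling kinks. The criterion does not apply to the small kink or to $\eta>0$, since these kinks have an internal mode of oscillation. For $\eta>0$, this is the much studied vibration of two bound sine-Gordon kinks \cite{CPS,SS}. Chen, Li, and Yang \cite{CLY} recently proved asymptotic stability for sufficiently small $\eta>0$, by perturbing off the integrable case. In this paper we treat both families with no smallness assumption on the coupling.

To state the results, rescale $(t,x)$ so that $W''=1$ at the zeros of $W$, and translate $\phi$ and $x$ so that $H$ is odd. For the kinks under consideration, the linearized operator
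\[L=-\partial_x^2+W''(H)\]
has spectrum $\{0,\lambda^2\}\cup[1,\infty)$ with $0<\lambda<1$, and $\lambda\to0$ as $\eta\to\infty$ (see Lemma \ref{l:spec}). For $\omega>0$, let $Y_\omega$ be the odd solution of $LY_\omega=\omega^2Y_\omega$ with $Y_\omega'(0)=\omega$. The internal mode is $Y=Y_\lambda$. A formal solution $H+\sum_{n\ge1}e^{in\lambda t}\vp_n$ with $\vp_1=Y$ must satisfy
\begin{equation}\label{e:harm}
(L-n^2\lambda^2)\vp_n=-F_n,\qquad F_n:=\text{coefficient of $\zeta^n$ in }W'\Big(H+\sum_{1\le j<n}\zeta^j\vp_j\Big).
\end{equation}
This determines an odd, exponentially decaying $\vp_n$ as long as $n\lambda<1$. If
\begin{equation}\label{e:window}
(N-1)\lambda<1<N\lambda,
\end{equation}
then the $N$th harmonic is the first one in the continuous spectrum. It radiates when the \emph{Fermi golden rule}
\begin{equation}\label{e:fgr}
\Gamma_N:=\int_\R F_N\,Y_{N\lambda}\dd x\neq0
\end{equation}
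holds. Our first result verifies this condition.

\begin{theorem}\label{t:fgr}
\textup{(a)} For every small kink, and for the $4\pi$-kink with $0<\eta\le1$, one has $\lambda>\frac12$ and $\Gamma_2<0$.

\textup{(b)} There is a set $\Sigma\subset(1,\infty)$ with no finite accumulation point such that, for every $\eta\in(0,\infty)\setminus\Sigma$, the $4\pi$-kink satisfies \eqref{e:window} and \eqref{e:fgr} for some $N\ge2$.
\end{theorem}

The proof is in Sections \ref{s:second} and \ref{s:higher}. It leads to our main theorem.

\begin{theorem}\label{t:main}
The small kink is asymptotically stable for every $\eta<-\frac14$. The $4\pi$-kink is asymptotically stable for every $\eta\in(0,\infty)\setminus\Sigma$, and in particular for every $\eta\in(0,1]$.
\end{theorem}

Together with \cite{KMMV}, this shows that all kinks of \eqref{e:main} are asymptotically stable when $\eta$ lies outside the locally finite set $\{-\frac14,0\}\cup\Sigma$. The set $\Sigma$ consists of the sequence of couplings at which $1/\lambda$ is an integer, and of at most finitely many further points between consecutive terms of that sequence. We do not know whether such further points exist. We make no claim for $\eta\in\Sigma$, or for the degenerate case $\eta=-\frac14$.

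The main new content is Theorem \ref{t:fgr}. The difficulty is that $\lambda$ and $Y_\omega$ are not explicit, the integrals oscillate, and $F_N$ contains nested resolvents. We first prove an identity for products of three waves (Lemma \ref{l:three}), which removes the part of $\Gamma_2$ that cancels in the sine-Gordon case. What remains can be expanded in a series with nonnegative coefficients, and a recurrence shows that every term has the same sign. For higher harmonics, we use that $\Gamma_n$ is analytic in the coupling up to a square root branch point at $(n-1)\lambda=1$. The difference of its two branches is a multiple of $\Gamma_{n-1}B_n$, where $B_n$ is a single three-wave integral whose leading term as $\eta\to0$ can be computed for all $n$. Hence $\Gamma_n\not\equiv0$ by induction, and $\Gamma_n$ itself never has to be evaluated.

The passage to Theorem \ref{t:main} combines known methods. We give it in full, because the stability theorem of \cite{CLY} assumes $N=2$ and a repulsivity condition. The scheme of pairing a virial functional with a functional that detects the golden rule is due to Kowalczyk, Martel, and Mu\~noz \cite{KMM1}. We use the truncated form of the second functional found by Kowalczyk and Martel \cite{KM}, and a version of the cubic estimate of \cite{KMM2}. Virial functionals for moving kinks come from \cite{KMMV}, and the idea of inserting a velocity corrected by means of the conservation laws comes from \cite{CLY}. High order profiles, and the use of a smoothing estimate in place of repulsivity, follow Cuccagna and Maeda \cite{CM1,CM2}.

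We close with some related work. The nonlinear Fermi golden rule goes back to Sigal \cite{Sig} and to Soffer and Weinstein \cite{SW}. Odd perturbations of kinks with internal modes are treated in \cite{KM,CM1}, with the golden rule as a hypothesis. According to \cite{CLY}, a recent preprint of Kowalczyk and Martel, which we have not seen, covers moving kinks with several internal modes. Analyticity in a parameter was applied in \cite{CM3} to a third order golden rule for the Schr\"odinger equation. For dispersive results in weighted spaces, see \cite{GP} for odd perturbations of some double sine-Gordon kinks, and \cite{LS,CL} for the sine-Gordon kink.

\section{Spectrum of the linearized operator}\label{s:spec}

We begin by writing out the two normalized families, together with a parameter $\eps$ and a variable $r$ that decreases from $1$ to $0$ on $x\ge0$.

\emph{Case I} ($\eta>0$). Let $\eps=4\eta/(1+4\eta)\in(0,1)$. Then $W=1+\cos\phi-\frac\eps2(1+\cos\phi)^2$, and
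\[H=2\arctan\left(\sqrt{1-\eps}\,\sinh x\right),\qquad r:=\cos^2\frac H2=\frac1{1+(1-\eps)\sinh^2x}.\]

\emph{Case II} (small kink). Let $c=1/(4|\eta|)$ and $\eps=(1-c)/2\in(0,\frac12)$. Then $W=(\cos\phi-c)^2/(2(1-c^2))$, and
\[H=2\arctan\Big(\sqrt{\tfrac{1-c}{1+c}}\,\tanh\frac x2\Big),\qquad r:=\sech^2\frac x2.\]

Put $h=H'$, $P=h'/h$, and $D=\partial_x-P$. Then $L=D^*D$ and $DD^*=-\partial_x^2+1-q$, where $W''(H)=P^2+P'$ and $1-q=P^2-P'=h(1/h)''$. In Case I,
\begin{equation}\label{e:I}
h^2=4r(1-\eps r),\quad W''(H)=1-(2+6\eps)r+8\eps r^2,\quad q=2\eps r\sech^2x=\frac{2\eps(1-\eps)r^2}{1-\eps r}.
\end{equation}
In Case II,
\begin{equation}\label{e:II}
h=\frac{\sqrt{1-c^2}\;r}{2(1-\eps r)},\qquad P=-\frac{\tanh(x/2)}{1-\eps r},\qquad q=\frac c{\cosh x+c}=\frac{cr}{2(1-\eps r)}.
\end{equation}
The even function $X_\omega:=\omega^{-1}DY_\omega$ satisfies $DD^*X_\omega=\omega^2X_\omega$, $X_\omega(0)=1$, and
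\begin{equation}\label{e:XY}
Y_\omega'=PY_\omega+\omega X_\omega,\qquad X_\omega'=-PX_\omega-\omega Y_\omega.
\end{equation}

\begin{lemma}\label{l:spec}
The spectrum of $L$ is $\{0,\lambda^2\}\cup[1,\infty)$ with $0<\lambda<1$, and $Lu=u$ has no nonzero bounded solution. The eigenfunctions are $h$ and $Y=Y_\lambda$, and $X:=X_\lambda$ is positive. Let $\kappa=\sqrt{1-\lambda^2}$. In Case \textup{II}, $\kappa<\frac12$. In Case \textup{I}, $\lambda$ is analytic in $\eps$ with $d\lambda/d\eps<0$, and
\begin{equation}\label{e:kappa}
\kappa(\kappa+1)\le2\eps\le1+\kappa^2.
\end{equation}
\end{lemma}

\begin{proof}
Since $q>0$, the operator $DD^*$ has a positive even ground state with eigenvalue $\lambda^2<1$. Moreover $\lambda>0$, because $1/h\notin L^2$. We have $q<2b^2\sech^2(bx)$, with $b=1$ in Case I and $b=\frac12$ in Case II.

Let $u\not\equiv0$ be a bounded solution of $DD^*u=\omega^2u$ with $\omega^2\le1$, and suppose that $u$ has a zero. After a reflection and a change of sign, its last zero is some $x_0\ge0$, and $u>0$ on $(x_0,\infty)$. On that interval,
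\[\big(u'\tanh(bx)-bu\sech^2(bx)\big)'=\big(1-\omega^2-q+2b^2\sech^2(bx)\big)u\tanh(bx)>0.\]
The function being differentiated is nonnegative at $x_0$ and tends to $0$ at infinity, which is absurd. So we may take $u>0$. If $\omega^2<1$, then $u$ is the ground state. If $\omega^2=1$, then $u$ is bounded and strictly concave, which is impossible. Applying $D$ and $D^*$ transfers these facts to $L$.

The lowest eigenvalue of $-\partial_x^2-l(l+1)b^2\sech^2(bx)$ is $-l^2b^2$. By comparison, $\kappa<\frac12$ in Case II. In Case I we have $2\sech^2x-q=2(1-\eps)r$, so that
\[2\sech^2x-2(1-\eps)\le q\le2\eps\sech^2x,\]
which gives \eqref{e:kappa}. Finally, $\lambda^2$ is a simple eigenvalue and $\partial_\eps q>0$.
\end{proof}

In Case I, \eqref{e:kappa} shows that $\lambda$ decreases from $1$ to $0$. If $\eta\le1$, then $\kappa(\kappa+1)\le\frac85<\frac34+\frac{\sqrt3}2$, and hence $\lambda>\frac12$.

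The next identity involves the bounded odd function $\tau:=-q'/h$, which is zero for the sine-Gordon equation.

\begin{lemma}\label{l:three}
Let $\omega_1=\lambda$ and $\omega_3=\omega_1+\omega_2$, and write $X_j,Y_j$ for $X_{\omega_j},Y_{\omega_j}$. If these functions are bounded, then
\[\int_\R W'''(H)Y_1Y_2Y_3=\int_\R\tau\,(Y_1X_2X_3+X_1Y_2X_3-X_1X_2Y_3).\]
\end{lemma}

\begin{proof}
The bounded function $\sigma=-P'/h$ satisfies $\sigma'-P\sigma=\tau$ and $W'''(H)=-4P\sigma-\tau$. Let
\[Q=X_1X_2Y_3-Y_1Y_2Y_3-Y_1X_2X_3-X_1Y_2X_3.\]
When we differentiate $Q$ using \eqref{e:XY}, the terms containing the frequencies cancel, and $Q'=-PQ-4PY_1Y_2Y_3$. Therefore
\[(\sigma Q)'=W'''(H)Y_1Y_2Y_3+\tau(Q+Y_1Y_2Y_3).\]
We integrate, and use that $X_1$ and $Y_1$ decay exponentially.
\end{proof}

We will also need a smoothing estimate. Let $f_\mu$ be the Jost solution of $Lf=(1-\mu^2)f$ with $f_\mu\sim e^{-\mu x}$ as $x\to+\infty$, and let $\Pi$ be the orthogonal projection onto $\{h,Y\}^\perp$.

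\begin{lemma}\label{l:smooth}
Fix $a>0$. Let $\xi\in C([0,T];H^1\times L^2)$ satisfy $\xi(0)=0$ and
\begin{equation}\label{e:xi}
\partial_t\xi_1=\xi_2+k_1,\qquad\partial_t\xi_2=-L\xi_1+k_2+\partial_xk_3,
\end{equation}
where the $k_j\in L^2([0,T]\times\R)$ have compact support. Then, uniformly in $T$,
\[\|e^{-a|x|}\Pi\xi_1\|_{L^2([0,T]\times\R)}\lesssim\sum_j\|k_j\|_{L^1_xL^2_t}.\]
\end{lemma}

\begin{proof}
For $\omega^2=1-\mu^2$ with $\re\mu>0$, the kernel of $(L-\omega^2)^{-1}$ is
\[f_\mu(\max(x,x'))\,f_\mu(-\min(x,x'))/w(\mu),\]
where $w$ is the Wronskian. We use the following standard facts \cite{DT}, valid for $\re\mu\ge0$. First,
\[|f_\mu(x)|+(1+|\mu|)^{-1}|f_\mu'(x)|\lesssim(1+\max(-x,0))e^{-x\re\mu}.\]
Second, $w$ is continuous, $w(\mu)\sim2\mu$ at infinity, and $w$ vanishes only at eigenvalues, or at $\mu=0$ if $Lu=u$ has a nonzero bounded solution. By Lemma \ref{l:spec}, the only zeros are $1$ and $\kappa$. Hence the kernel $K_\omega$ of $(L-\omega^2)^{-1}\Pi$ satisfies
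\[(1+|\omega|)|K_\omega(x,x')|+|\partial_{x'}K_\omega(x,x')|\lesssim1+|x|\]
outside two small discs around these points. It is holomorphic in the discs, so the bound holds there too by the maximum principle.

Extend $k_j$ by zero for $t>T$, and let $\hat\xi(\omega)=\int_0^\infty e^{-i\omega t}\xi\dd t$ for $\im\omega<0$. Then $(L-\omega^2)\hat\xi_1=i\omega\hat k_1+\hat k_2+\partial_x\hat k_3$, so that
\[|\Pi\hat\xi_1(\omega,x)|\lesssim(1+|x|)\sum_j\int|\hat k_j(\omega,x')|\dd x'.\]
Take the $L^2$ norm in $\re\omega$, apply the Minkowski inequality and Plancherel's theorem, and let $\im\omega\to0$.
\end{proof}

\section{The golden rule at the second harmonic}\label{s:second}

The goal of this section is Theorem \ref{t:fgr}(a). We show that $\Gamma_2<0$ whenever $\lambda>\frac12$. Let $g=Y_{2\lambda}$, which is then bounded. We have $F_2=\frac12W'''(H)Y^2$, and \eqref{e:XY} gives $(Xg-2YX_{2\lambda})'=3\lambda Yg$. By Lemma \ref{l:three} and Fubini's theorem,
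\begin{equation}\label{e:Gamma2}
\Gamma_2=-\int_0^\infty\tau X(Xg-2YX_{2\lambda})=-3\lambda\int_0^\infty Y\Theta g,\qquad\Theta(x):=\int_x^\infty\tau X.
\end{equation}
From now on $x>0$, and we use $r$ as a variable. By \eqref{e:XY} and the definition of $\tau$,
\begin{equation}\label{e:int}
\frac Yh=\lambda\int_0^x\frac Xh,\qquad hX=\lambda\int_x^\infty hY,\qquad\Theta=\int_0^r\frac{\partial_rq}{h^2}\,hX\dd r.
\end{equation}

In Case I, let $e_s=\sqrt{1-r}\,r^{s/2}$. Using $r'=-2r\sqrt{(1-r)(1-\eps r)}$ and \eqref{e:I}, we compute
\begin{equation}\label{e:recI}
\begin{gathered}
(L-\omega^2)e_s=-(s^2+\omega^2-1)e_s+\beta(s)e_{s+2}-\nu(s)e_{s+4},\\
\beta(s)=(s+3)(s+\eps(s-2)),\qquad\nu(s)=\eps(s+5)(s-1).
\end{gathered}
\end{equation}
We also set $\alpha(s)=s^2-\kappa^2$ and $s_j=\kappa+2j$.

In Case II, let $e_s=\sqrt{1-r}\,r^s$. Using $r'=-r\sqrt{1-r}$ and \eqref{e:II}, we compute
\begin{equation}\label{e:recII}
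\begin{gathered}
(1-\eps r)h^{-1}(L-\lambda^2)(he_s)=-\alpha(s)e_s+\beta(s)e_{s+1}-\nu(s)e_{s+2},\\
\alpha(s)=(s+1)^2-\kappa^2,\quad\beta(s)=(s+\tfrac12)(s+3)+\eps(s^2+\lambda^2),\quad\nu(s)=\eps(s+\tfrac12)(s+1).
\end{gathered}
\end{equation}
Here we set $s_j=\kappa-1+j$.

\begin{lemma}\label{l:U}
Up to a positive constant factor, $Y=e_{s_0}U(r)$ in Case \textup{I} and $Y=he_{s_0}U(r)$ in Case \textup{II}. The function $U=1+\sum_{j\ge1}U_jr^j$ is holomorphic for $|r|<1/\eps$ and positive on $[0,1/\eps)$, and $U_j\le0$ for all $j\ge1$. In Case \textup{II}, the function $\sqrt{r-1}\,r^{\kappa-1}U(r)$ increases on $(1,1/\eps)$.
\end{lemma}

\begin{proof}
In the disc $|r|<1/\eps$, the eigenvalue equation is singular only at $r=0$ and $r=1$. The decaying solution is the Frobenius solution at $r=0$ with the larger exponent, which has the stated form. Since $Y$ is odd, $U$ is an even analytic function of $x$ near $x=0$, and hence is analytic in $r$ near $r=1$. So $U$ is holomorphic in the whole disc, and $U_j$ decays exponentially.

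By \eqref{e:int}, $U>0$ on $[0,1]$. The interval $1<r<1/\eps$ corresponds to a segment $x=i\theta$, $\theta>0$. On it, $h>0$ and $q\ge q(0)>\kappa^2$, the last inequality because $-\kappa^2$ is an eigenvalue of $-\partial_x^2-q$. Since $\partial_\theta^2X=(q-\kappa^2)X$, the function $X$ is positive on the segment. Then \eqref{e:int} shows that $Y/(ih)$ is positive and increasing there. This gives the positivity of $U$ and the last claim.

Write $\alpha_j=\alpha(s_j)$, and likewise $\beta_j,\nu_j$. By \eqref{e:recI} or \eqref{e:recII},
\[\beta_jU_j=\alpha_{j+1}U_{j+1}+\nu_{j-1}U_{j-1},\qquad j\ge1.\]
We have $\nu_0<0$, since $\kappa<1$ in Case I and $\kappa<\frac12$ in Case II. For $j\ge1$ we have $\alpha_j,\nu_j>0$ and
\[\beta_j-\alpha_j-\nu_j=\begin{cases}3s_j(1-\eps)-\eps+\kappa^2&\text{in Case I},\\(1-\eps)(\frac32s_j-\lambda^2)+\frac32-\frac\eps2&\text{in Case II}.\end{cases}\]
Both expressions are positive; in Case I we use $\eps-\kappa^2\le1-\eps$, which is part of \eqref{e:kappa}. Take positive parts in the recurrence, drop the negative term $\nu_0U_0$, and sum over $j\ge1$. This gives $\sum_{j\ge1}(\beta_j-\alpha_j-\nu_j)\max(U_j,0)\le0$, so $U_j\le0$.
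\end{proof}

Let $\cC_p$ be the set of functions $r^p\sum_{j\ge0}c_jr^j$, convergent on $(0,1)$, with $c_0>0$ and all $c_j\ge0$. We will use the following observation:
\begin{equation}\label{e:div}
\parbox{0.8\textwidth}{if a series $f=1+\sum_{j\ge1}f_jr^j$ with all $f_j\le0$ is positive on $[0,1/\eps)$, then $f/(1-br)\in\cC_0$ for $\eps\le b\le1$.}
\end{equation}
Indeed, the $J$th coefficient of the quotient is $b^J(1+\sum_{j=1}^Jf_jb^{-j})\ge0$.

\begin{proof}[Proof of Theorem \textup{\ref{t:fgr}(a)}]
By \eqref{e:Gamma2}, we must show that $\int_0^\infty Y\Theta g>0$. The series below may be integrated term by term against the bounded function $g$, since their terms are nonnegative and their sums are integrable.

\emph{Case I.} Since $h\dd x=-\dd r/\sqrt{r(1-r)}$, the function $hX$ is a positive multiple of $\int_0^rr^{(\kappa-1)/2}U\dd r$. Up to a positive constant, this is $r^{(\kappa+1)/2}$ times a series to which \eqref{e:div} applies. So $hX/(1-\eps r)\in\cC_{(\kappa+1)/2}$. Also $r^{-1}\partial_rq\in\cC_0$, and therefore \eqref{e:int} and \eqref{e:I} give $\Theta\in\cC_{(\kappa+3)/2}$. By \eqref{e:div} with $b=1$, we have $Y\in(1-r)^{3/2}\cC_{\kappa/2}$. Thus $Y\Theta$ is a nonzero sum of nonnegative multiples of the functions $e_s-e_{s+2}$ with $s\ge3+2\kappa$. With $M_s=\int_0^\infty e_sg$, it suffices to prove
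\begin{equation}\label{e:M}
M_s>M_{s+2}>0\qquad\text{for }s\ge3+2\kappa.
\end{equation}

This holds for large $s$, because $e_s$ and $e_s-e_{s+2}$ are positive and concentrate near $x=0$, where $g>0$. Pairing \eqref{e:recI} with $g$, we get
\[(s^2+3-4\kappa^2)M_s=\beta(s)M_{s+2}-\nu(s)M_{s+4}.\]
There is no boundary term, since $e_s(0)=g(0)=0$. So \eqref{e:M} for $s+2$ implies \eqref{e:M} for $s$, provided $\beta(s)-\nu(s)\ge s^2+3-4\kappa^2$. Using $\eps\le(1+\kappa^2)/2$ and $s\ge3+2\kappa$, we find
\[\beta(s)-\nu(s)-(s^2+3-4\kappa^2)=3s(1-\eps)-\eps-3+4\kappa^2\ge(1+3\kappa)(1-\kappa^2)>0.\]
Hence \eqref{e:M} follows by downward induction.

\emph{Case II.} By \eqref{e:div}, $Y\in\sqrt{1-r}\;\cC_\kappa$. Since $h\in\cC_1$ and $\sqrt{1-r}\dd x=-\dd r/r$, we obtain $hX\in\cC_{\kappa+1}$. The function $h^{-2}\partial_rq$ is a positive multiple of $r^{-2}$, so $\Theta\in\cC_\kappa$. It therefore suffices to prove that $M_s:=\int_0^\infty Yr^sg$ is positive for all $s>0$.

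By Lemma \ref{l:U}, $-r\partial_rU/U=\sum_{j\ge1}d_jr^j$ for $|r|<1/\eps$, with $d_j\ge0$. The last claim of that lemma says that $\sum d_jr^j\le\kappa-1+r/(2(r-1))$ for $1<r<1/\eps$. Letting $r\to1/\eps$, we find
\[\sum_{j\ge1}d_j\eps^{-j}\le\kappa-1+\frac1{2(1-\eps)}<\frac12.\]
So the numbers $l_j=\eps^j-d_j$ lie in $[\eps^j/2,\eps^j]$. As $\eps<\frac12$, they decrease, and $l_1<\frac12$. Consequently,
\[\sqrt{1-r}\;\frac{Y'}Y=\frac r2-(1-r)\Big(\kappa+\sum_{j\ge1}l_jr^j\Big)=-\kappa+\sum_{j\ge1}p_jr^j\qquad\text{with all }p_j\ge0.\]
Now $(L-4\lambda^2)(Yr^s)$ is orthogonal to $g$. Since $(r^s)'=-s\sqrt{1-r}\,r^s$ and $(r^s)''=s^2r^s-s(s+\frac12)r^{s+1}$, this means that
\[(3\lambda^2+s^2+2\kappa s)M_s=s(s+\tfrac12)M_{s+1}+2s\sum_{j\ge1}p_jM_{s+j}.\]
As before, $M_s>0$ for large $s$. Downward induction gives $M_s>0$ for all $s>0$.
\end{proof}

\section{The golden rule at higher harmonics}\label{s:higher}

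Throughout this section we are in Case I. Let $\eps_1=0$, and for $n\ge2$ define $\eps_n$ by $n\lambda(\eps_n)=1$. Then $\eps_2>\frac45$, the sequence $\eps_n$ increases to $1$, and \eqref{e:window} means $\eps_{N-1}<\eps<\eps_N$. For $n\ge3$, set
\[B_n(\eps)=\int_\R W'''(H)\,Y\,Y_{(n-1)\lambda}\,Y_{n\lambda}.\]

We first record some analyticity properties. We have $W''(H)-1=O(e^{-2|x|})$, locally uniformly for complex $\eps$ near $(0,1)$. By its Volterra equation, $f_\mu$ is therefore holomorphic in $(\eps,\mu)$ for $\re\mu>-1$. For odd $F$ and $\omega^2=1-\mu^2$, the function $(L-\omega^2)^{-1}F$ is given on $x>0$ by
\begin{equation}\label{e:res}
R(\mu)F(x)=\frac1{\omega f_\mu(0)}\left(f_\mu(x)\int_0^xY_\omega F+Y_\omega(x)\int_x^\infty f_\mu F\right).
\end{equation}
By Lemma \ref{l:spec}, $f_\mu(0)\ne0$ for $0\le\mu<\kappa$, and $Y$ is a multiple of $f_\kappa$. It follows inductively that $\vp_1,\dots,\vp_{n-1}$ and $F_n$ are analytic in $\eps\in(\eps_{n-1},1)$, with locally uniform exponential decay in $x$. For $\omega$ close to $[1,\infty)$, the function $Y_\omega$ grows at most at a small exponential rate. Hence $\Gamma_n$ is analytic on a neighborhood of $(\eps_{n-1},\eps_n]$, and $B_n$ is analytic on a neighborhood of $(0,\eps_{n-1}]$.

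\begin{lemma}\label{l:B}
For each $n\ge3$, the limit of $B_n(\eps)/\eps$ as $\eps\to0$ is negative.
\end{lemma}

\begin{proof}
As $\eps\to0$, we have $\lambda\to1$, $Y\to\tanh x$, $X\to1$, and $\tau/\eps\to4\tanh x\sech^3x$. At $\eps=0$,
\[X_\omega=\cos kx,\qquad Y_\omega=\omega^{-1}(k\sin kx+\tanh x\cos kx),\qquad k=k_\omega:=\sqrt{\omega^2-1}.\]
We may pass to the limit in Lemma \ref{l:three} by dominated convergence. Indeed, $|\tau|\lesssim\eps e^{-3|x|}$, the functions $X_\omega,Y_\omega$ are uniformly bounded for $\frac32\le\omega\le n$, and $|X|+|Y|\le2e^{|x|}$ by \eqref{e:XY} and $|P|\le1$.

Let $p=n(n-1)$ and $K_\pm=k_n\pm k_{n-1}$. The limit equals
\[2\sum_\pm\int_\R\tanh x\sech^3x\left[\Big(1+\frac1p\Big)\tanh x\cos K_\pm x+\Big(\pm\frac{k_{n-1}}{n-1}-\frac{k_n}n\Big)\sin K_\pm x\right]\dd x.\]
Let $S(K)=\int_\R\sech^3x\cos Kx\dd x=\frac\pi2(1+K^2)\sech\frac{\pi K}2$. Integration by parts gives
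\[\int_\R\tanh x\sech^3x\sin Kx=\frac K3S(K),\qquad\int_\R\tanh^2x\sech^3x\cos Kx=\frac{3-K^2}{12}S(K).\]
Since $K_\pm^2=2p-1\pm2k_nk_{n-1}$, we also have
\[K_\pm\Big(\pm\frac{k_{n-1}}{n-1}-\frac{k_n}n\Big)=\frac{K_\pm^2-4p-1}{2p}.\]
Altogether,
\[\lim_{\eps\to0}\frac{B_n(\eps)}\eps=-\frac1{6p}\sum_\pm\left((p-1)K_\pm^2+5p-1\right)S(K_\pm)<0.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{t:fgr}(b)}]
We show by induction that $\Gamma_n$ has finitely many zeros in $(\eps_{n-1},\eps_n)$. For $n=2$ it has none, by Section \ref{s:second}.

Let $n\ge3$. Near $\eps_{n-1}$, put $\omega=(n-1)\lambda$ and $\mu^2=1-\omega^2$. Since $d\lambda/d\eps\ne0$, the parameter $\eps$ is an analytic function of $\mu^2$, and $\eps>\eps_{n-1}$ corresponds to $\mu>0$. By \eqref{e:harm},
\[F_n=W'''(H)Y\vp_{n-1}+\tilde F_n,\qquad\vp_{n-1}=-R(\mu)F_{n-1}.\]
Here $\tilde F_n$ and $F_{n-1}$ involve only $\vp_1,\dots,\vp_{n-2}$. They are therefore analytic in $\mu^2$ near $0$, with uniform exponential decay. Because $f_0(0)\ne0$, formula \eqref{e:res} continues $\vp_{n-1}$ holomorphically to all small complex $\mu$, with a small exponential rate of growth in $x$. The decay of $Y$ absorbs this growth. So $\Gamma_n$ extends to a holomorphic function $\hat\Gamma_n(\mu)$ near $\mu=0$.

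The Wronskian $f_\mu'f_{-\mu}-f_\mu f_{-\mu}'$ equals $-2\mu$. Comparing Cauchy data at $x=0$, we obtain
\[\frac{f_\mu}{f_\mu(0)}-\frac{f_{-\mu}}{f_{-\mu}(0)}=-\frac{2\mu\,Y_\omega}{\omega f_\mu(0)f_{-\mu}(0)}.\]
Inserting this in \eqref{e:res} shows that $\vp_{n-1}(\mu)-\vp_{n-1}(-\mu)$ is a multiple of $\Gamma_{n-1}Y_\omega$, and that
\[\hat\Gamma_n(\mu)-\hat\Gamma_n(-\mu)=\frac{\mu\,\Gamma_{n-1}(\eps)\,B_n(\eps)}{\omega^2f_\mu(0)f_{-\mu}(0)}.\]
Both $\Gamma_{n-1}$ and $B_n$ are analytic at $\eps_{n-1}$. Neither vanishes identically near that point, by the induction hypothesis and Lemma \ref{l:B}. Therefore $\hat\Gamma_n\not\equiv0$. The zeros of $\Gamma_n$ then cannot accumulate at $\eps_{n-1}$, or at any point of $(\eps_{n-1},\eps_n]$. This completes the induction.

We take for $\Sigma$ the values of $\eta$ that correspond to these zeros or to one of the $\eps_n$, $n\ge2$.
\end{proof}

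\section{Orbital stability and decomposition of the solution}\label{s:orbit}

For the rest of the paper we fix a kink that satisfies \eqref{e:window} and \eqref{e:fgr}. We first construct an approximate wobbling kink. For $z\in\mathbb C$, let $\cD=i(z\partial_z-\bar z\partial_{\bar z})$. We look for
\[\Phi(x,z)=H+\sum_{1\le j+l\le N}z^j\bar z^l\vp_{jl}(x),\qquad\Omega^2=\lambda^2+\sum_{1\le l<N/2}b_l|z|^{2l},\]
with $\vp_{jl}=\vp_{lj}$ real, odd, and exponentially decaying, $\vp_{10}=Y$, and $\vp_{N0}=0$, such that
\begin{equation}\label{e:Phi}
\Omega^2\cD^2\Phi-\partial_x^2\Phi+W'(\Phi)=(z^N+\bar z^N)F_N+O(|z|^{N+1}).
\end{equation}
The coefficient of $z^j\bar z^l$ prescribes $(L-(j-l)^2\lambda^2)\vp_{jl}$ in terms of the coefficients of lower degree. The prescribed function is odd because $W$ is even. If $|j-l|\ne1,N$, the operator is invertible on odd functions. If $j=l+1$, the prescribed function contains $b_lY$, and we choose $b_l$ to make it orthogonal to $Y$. This gives \eqref{e:Phi}, with $\vp_{j0}=\vp_j$ for $j<N$.

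Next we apply a Lorentz boost. For small $v$, define
\[\Psi_1(x;v,z)=\Phi\left(\gamma x,ze^{-i\Omega\gamma vx}\right),\qquad\mathcal T=-v\partial_x+\gamma^{-1}\Omega\cD,\qquad\Psi_2=\mathcal T\Psi_1.\]
Fix a small $a>0$, let $\rho=e^{-a|x|}$, and write $f=O_{\rm loc}(b)$ if $|f|+|\partial_xf|\lesssim b\rho^3$. Then $\Psi(\cdot\,;v,0)=\mathbf H_v$, and \eqref{e:Phi} gives
\begin{equation}\label{e:Psi}
\mathcal R:=\mathcal T\Psi_2-\partial_x^2\Psi_1+W'(\Psi_1)=(z^N+\bar z^N)F_N+O_{\rm loc}\big((|v|+|z|)|z|^N\big).
\end{equation}

Let $\phi$ be a solution whose data are at distance at most $\delta$ from $\mathbf H_0$. By orbital stability \cite[Theorem 1]{KMMV}, for small $\delta$ the solution is global and remains within $O(\delta)$ of the translates of $\mathbf H_0$ in $H^1\times L^2$. At $v=z=0$ we have
\[\partial_x\Psi=(h,0),\qquad\partial_v\Psi=(0,-h),\qquad\partial_z\Psi=(Y,i\lambda Y).\]
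The implicit function theorem therefore gives $C^1$ functions $y(t),v(t),z(t)$ such that
\[(\phi,\partial_t\phi)(t,x+y)=\Psi(x;v,z)+u(t,x),\qquad\langle u_j,h\rangle=\langle u_j,Y\rangle=0\quad(j=1,2),\]
and
\begin{equation}\label{e:small}
|v|+|z|+\|u\|_{H^1\times L^2}+\|u_1\|_{L^\infty}\lesssim\delta.
\end{equation}
Let $D_t=\partial_t-\dot y\partial_x$ and $G_1=W'(\Psi_1+u_1)-W'(\Psi_1)$. The equation for $u$ is
\begin{equation}\label{e:u}
D_tu_1=u_2+f_1,\qquad D_tu_2=\partial_x^2u_1-G_1+f_2.
\end{equation}
Here, with $m=(\dot y-v,\ \dot v,\ \dot z-i\gamma^{-1}\Omega z)$,
\begin{equation}\label{e:f}
\begin{aligned}
f&=m_1\partial_x\Psi-m_2\partial_v\Psi-(m_3\partial_z+\bar m_3\partial_{\bar z})\Psi-(0,\mathcal R)\\
&=\big(m_1h-2(\re m_3)Y,\ m_2h+2\lambda(\im m_3)Y-(z^N+\bar z^N)F_N\big)+O_{\rm loc}\big(\delta(|m|+|z|^N)\big).
\end{aligned}
\end{equation}
Write $\|\cdot\|$ for the norm of $L^2(\R)$, and set
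\[\Lambda=\|\rho\,\partial_xu_1\|+\|\rho u_1\|+\|\rho u_2\|,\qquad\cQ=\|\rho u_1\|^2+|z|^N\Lambda+\delta\Lambda^2.\]
We pair \eqref{e:u} with $h$ and $Y$, and use $G_1=W''(H)u_1+O(\delta|u_1|)$. This gives $|m|\lesssim|z|^N+(\delta+|m|)\Lambda+\delta|m|$. Hence
\begin{equation}\label{e:m}
|m|\lesssim|z|^N+\delta\Lambda,\qquad f=O_{\rm loc}(|z|^N+\delta\Lambda),\qquad|\dot y|\lesssim\delta.
\end{equation}

Define $G=W(\Psi_1+u_1)-W(\Psi_1)-W'(\Psi_1)u_1$ and the densities
\[p=u_2\,\partial_xu_1,\qquad e=\tfrac12u_2^2+\tfrac12(\partial_xu_1)^2+G.\]
By \eqref{e:u}, in the sense of distributions,
\begin{equation}\label{e:laws}
\begin{gathered}
D_tp=\partial_x(e-2G)+R_1,\qquad D_te=\partial_xp+R_2,\\
D_t(u_1u_2)=u_2^2-(\partial_xu_1)^2-u_1G_1+\partial_x(u_1\partial_xu_1)+R_3.
\end{gathered}
\end{equation}
With $G_2=G_1-W''(\Psi_1)u_1=O(u_1^2)$, the remainders are
\begin{gather*}
R_1=G_2\partial_x\Psi_1+u_2\partial_xf_1+f_2\partial_xu_1,\qquad R_3=f_1u_2+f_2u_1,\\
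R_2=G_2D_t\Psi_1+G_1f_1+\partial_xu_1\partial_xf_1+u_2f_2.
\end{gather*}
By \eqref{e:m}, they satisfy $\int(1+|x|)|R_j|\lesssim\cQ$.

The bound \eqref{e:m} on $\dot v$ will not be integrable in time. As in \cite{CLY}, we remedy this by correcting the velocity.

\begin{lemma}\label{l:V}
There is a function $V(t)$ with $|\dot V|\lesssim\cQ$ and $|V-v|+|V-\dot y|\lesssim|z|^N+\Lambda$.
\end{lemma}

\begin{proof}
Let $E_*=E[\phi]-\int e$, $\cP_*=\cP[\phi]-\int p$, and $V=-\cP_*/E_*$. Expanding the energy and the momentum, we find $E_*=E[\Psi]+O(\Lambda)\gtrsim1$ and $\cP_*=\cP[\Psi]+O(\Lambda)$. By conservation and \eqref{e:laws}, $|\dot V|\lesssim\cQ$. In view of \eqref{e:m}, it remains to prove
\begin{equation}\label{e:laue}
\cP[\Psi]+vE[\Psi]=O(|z|^N).
\end{equation}
By \eqref{e:Psi}, the energy and momentum densities of $\Psi$ satisfy
\[\mathcal Te^\Psi=\partial_xp^\Psi+\mathcal R\Psi_2,\qquad\mathcal Tp^\Psi=\partial_x(e^\Psi-2W(\Psi_1))+\mathcal R\,\partial_x\Psi_1.\]
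Integrating, we see that $\cD E[\Psi]$ and $\cD\cP[\Psi]$ are $O(|z|^N)$. Integrating the first identity against $x$ gives
\[\cP[\Psi]+vE[\Psi]=-\gamma^{-1}\Omega\,\cD\int xe^\Psi+O(|z|^N).\]
Since $\cD$ is the derivative with respect to $\arg z$, averaging over $\arg z$ yields \eqref{e:laue}.
\end{proof}

\section{Virial arguments}\label{s:vir}

Let $A>1/a$ be large. We take $\delta$ small depending on $A$. Implicit constants are independent of $A$, $\delta$, and the time $T>0$, while $C_A$ may depend on $A$. Define $\zeta=e^{-|x|/A}$ and $\psi=\int_0^x\zeta$, so that $|\psi|\le\min(|x|,A)$. Let
\[\cN^2=\|\zeta\partial_xu_1\|^2+A^{-2}\|\zeta u_1\|^2+A^{-2}\|\zeta u_2\|^2,\qquad\cS=|z|^N+\cN.\]
Note that $\Lambda\lesssim A\cN$. We collect harmless errors in the quantity
\[\cE_T=C_A\Big(\delta^2+\delta\int_0^T\cS^2\dd t\Big).\]
For functions of $t$, we write $F\simeq\tilde F$ if $|\int_0^T(F-\tilde F)|\le\cE_T$ for all $T$.

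\begin{proposition}\label{p:vir}
For all $T>0$,
\[\int_0^T\cN^2\lesssim\int_0^T\left(\|\rho u_1\|^2+|z|^{2N}\right)+\cE_T.\]
\end{proposition}

\begin{proof}
Consider the functionals
\[\mathcal I=\int\psi\,(p+Ve)+\frac{1-V^2}2\int\zeta u_1u_2,\qquad\mathcal I_j=\frac Vj\int\sgn(x)\,\zeta|u_1|^j\quad(j=2,3).\]
They are $O(A\delta^2)$, so their derivatives are $\simeq0$. In computing these derivatives, the terms with $\dot V$ are $\simeq0$ by Lemma \ref{l:V}. We may also replace $\dot y$ by $V$, because the Cauchy--Schwarz inequality and \eqref{e:small} give
\[|\dot y-V|\int\zeta\left(u_1^2+(\partial_xu_1)^2+u_2^2\right)\lesssim(|z|^N+\Lambda)\,\delta A\cN\le C_A\delta\cS^2.\]
Let
\[\theta=\partial_xu_1+Vu_2,\qquad b=\frac{1-V^2}A,\qquad w=\theta-\frac b2\sgn(x)u_1.\]
From \eqref{e:laws} and the identity
\[e-2G+2Vp+V^2e=\theta^2+(1-V^2)\left(\tfrac12u_2^2-\tfrac12(\partial_xu_1)^2-G\right),\]
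we obtain
\begin{equation}\label{e:dI}
0\simeq-\dot{\mathcal I}\simeq\int\zeta w^2+\frac b2\int\sgn(x)\zeta u_1w+(1-V^2)\int\zeta\left(\tfrac12u_1G_1-G\right)+O(\cQ).
\end{equation}
Here $\frac12u_1G_1-G=O(|u_1|^3)$.

Next, $V(u_2+V\partial_xu_1)=\theta-(1-V^2)\partial_xu_1$. Using the first equation in \eqref{e:u} and integrating by parts on each half-line, we get
\[0\simeq\dot{\mathcal I}_j\simeq\int\sgn(x)\zeta|u_1|^{j-2}u_1w+b\Big(\frac12-\frac1j\Big)\int\zeta|u_1|^j+\frac2j(1-V^2)|u_1(t,0)|^j.\]
For $j=2$, this replaces the second term of \eqref{e:dI} by $O(u_1(t,0)^2)$. For $j=3$, we use $u_1^2|w|\le\frac b{12}|u_1|^3+CA\delta w^2$ to conclude that
\[\int_0^T\!\!\int\zeta|u_1|^3\lesssim A^2\delta\int_0^T\!\!\int\zeta w^2+\cE_T.\]
Since $A^2\delta$ is small, \eqref{e:dI} now gives
\begin{equation}\label{e:w}
\int_0^T\!\!\int\zeta w^2\lesssim\int_0^T\left(\cQ+u_1(t,0)^2\right)+\cE_T.
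\end{equation}

We now pass from $w$ to $u$. The function $\tilde w=w-Vu_2=\partial_xu_1-\frac b2\sgn(x)u_1$ satisfies
\[\int\sgn(x)\zeta^2u_1\tilde w=\Big(\frac1A-\frac b2\Big)\|\zeta u_1\|^2-u_1(t,0)^2\ge\frac1{2A}\|\zeta u_1\|^2-u_1(t,0)^2.\]
It follows that
\begin{equation}\label{e:hardy}
\|\zeta\partial_xu_1\|^2+A^{-2}\|\zeta u_1\|^2\lesssim\|\zeta\tilde w\|^2+u_1(t,0)^2\lesssim\int\zeta w^2+u_1(t,0)^2+A^2\delta^2\cN^2.
\end{equation}
For $\varpi=\zeta$ or $\varpi=\rho$, integrating the last identity in \eqref{e:laws} against $\varpi^2$ gives
\begin{equation}\label{e:equi}
\int_0^T\|\varpi u_2\|^2\lesssim\int_0^T\left(\|\varpi\partial_xu_1\|^2+\|\varpi u_1\|^2+\cQ\right)+\cE_T.
\end{equation}
Finally, $u_1(t,0)^2\lesssim\|\rho u_1\|\Lambda$. Combining \eqref{e:w}, \eqref{e:hardy}, and \eqref{e:equi}, we arrive at
\[\int_0^T(\cN^2+\Lambda^2)\lesssim\int_0^T\left(\|\rho u_1\|+|z|^N+\delta\Lambda\right)\Lambda+\cE_T,\]
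and Young's inequality finishes the proof.
\end{proof}

\section{Conclusion of the proof}\label{s:conclusion}

It remains to control the two terms on the right in Proposition \ref{p:vir}. The first is handled by Lemma \ref{l:smooth}, and the second by the golden rule.

\begin{proposition}\label{p:time}
If $A$ is large enough, and then $\delta$ is small enough, we have $\int_0^\infty\cS^2\dd t\le C_A\delta^2$.
\end{proposition}

\begin{proof}
Let $\chi(x)=\chi_0(x/A)$, where $\chi_0$ is smooth, equals $1$ on $[-1,1]$, and is supported in $[-2,2]$. Then $\xi=\chi u$ solves \eqref{e:xi} with $k=(\chi f_1,\chi f_2,0)+\tilde k$, where
\begin{gather*}
\tilde k_1=\dot y\chi\partial_xu_1,\qquad\tilde k_3=\dot y\chi u_2,\\
\tilde k_2=-\chi(G_1-W''(H)u_1)-\dot y\chi'u_2-2\chi'\partial_xu_1-\chi''u_1.
\end{gather*}
These functions are supported in $|x|\le2A$ and satisfy $\|\tilde k\|\lesssim(A^{-1}+A\delta)\cN\lesssim A^{-1}\cN$. Therefore
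\begin{equation}\label{e:ktilde}
\|\tilde k(t)\|_{L^1}\lesssim A^{-1/2}\cN(t),\qquad\|\tilde k\|_{L^1_xL^2_t}^2\lesssim A^{-1}\int_0^T\cN^2.
\end{equation}

Since $\Pi u_1=u_1$, we have $\|\rho(u_1-\Pi\xi_1)\|\lesssim Ae^{-aA}\cN$. We apply Lemma \ref{l:smooth} to $\min(t,1)\,\xi$. The factor in time produces additional sources of norm $O(A^{1/2}\delta)$. By \eqref{e:m} and \eqref{e:ktilde},
\begin{equation}\label{e:loc}
\int_0^T\|\rho u_1\|^2\lesssim\int_0^T|z|^{2N}+A^{-1}\int_0^T\cS^2+\cE_T.
\end{equation}

Now let $g=Y_{N\lambda}$. By \eqref{e:window}, $g$ and $g'$ are bounded, and $\langle g,h\rangle=\langle g,Y\rangle=0$. Define
\[K=\int(\xi_2+iN\lambda\xi_1)g,\qquad\mathcal J=\bar z^NK+\frac{i\Gamma_N}{2N\lambda}\bar z^{2N}.\]
Then $|K|\le C_A\cN$ and $|\mathcal J|\le C_A\delta^2$. By \eqref{e:xi}, \eqref{e:f}, \eqref{e:m}, and \eqref{e:ktilde},
\[\dot K=iN\lambda K+\int\big((k_2+iN\lambda k_1)g-k_3g'\big)=iN\lambda K-\Gamma_N(z^N+\bar z^N)+O(A^{-1/2}\cS).\]
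Since $N\ge2$, we also have $\frac d{dt}\bar z^N=-iN\lambda\bar z^N+O(\delta\cS)$. Hence
\[\dot{\mathcal J}=-\Gamma_N|z|^{2N}+O\big((A^{-1/2}+C_A\delta)\cS^2\big).\]
As $\Gamma_N\ne0$, integration in time gives
\begin{equation}\label{e:z}
\int_0^T|z|^{2N}\lesssim A^{-1/2}\int_0^T\cS^2+\cE_T.
\end{equation}
Proposition \ref{p:vir}, \eqref{e:loc}, and \eqref{e:z} together imply
\[\int_0^T\cS^2\lesssim C_A\delta^2+(A^{-1/2}+C_A\delta)\int_0^T\cS^2.\]
We absorb the last term and let $T\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{t:main}}]
By Theorem \ref{t:fgr}, conditions \eqref{e:window} and \eqref{e:fgr} hold for some $N$. Suppose first that $v_0=0$. By Proposition \ref{p:time}, the function
\[|z|^{2N}+\int\zeta^2\left((\partial_xu_1)^2+u_1^2+u_2^2\right)\]
is integrable on $[0,\infty)$. Its derivative is bounded, by \eqref{e:u} and \eqref{e:m}, so it tends to zero. The function $\cQ$ is also integrable. By Lemma \ref{l:V}, $V$ has a limit $v_+$, and $v$ and $\dot y$ have the same limit. Thus $\Psi+u\to\mathbf H_{v_+}$ in $H^1(I)\times L^2(I)$ for every bounded interval $I$. Negative times are treated in the same way.

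For general $v_0$, let $\gamma_0=(1-v_0^2)^{-1/2}$ and
\[\tilde\phi(t,x)=\phi\big(\gamma_0(t+v_0x),\gamma_0(x+v_0t)\big).\]
We claim that the data of $\tilde\phi$ tend to $\mathbf H_0$ in $H^1\times L^2$ as those of $\phi$ tend to $\mathbf H_{v_0}$. On a fixed bounded interval, this follows from the energy estimate for the difference of two solutions. The energy current of $\tilde\phi$ is conserved, and has nonnegative flux through spacelike and null lines. So the energy of $\tilde\phi(0)$ on any bounded interval is at most
\[\gamma_0(E[\phi]+v_0\cP[\phi])=E[\mathbf H_0]+o(1).\]
Hence the energy of $\tilde\phi(0)$ outside a long fixed interval is small. Since the energy density dominates $\sqrt{2W(\tilde\phi)}\,|\partial_x\tilde\phi|$, the function $\tilde\phi(0)$ stays close to the limits $H(\pm\infty)$ on the two exterior half-lines. There $W$ controls the squared distance to these limits, and the claim follows.

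The first part of the proof therefore applies to $\tilde\phi$, and gives a timelike curve $(t,\tilde y(t))$ with limiting speeds $\tilde v_\pm$. By finite speed of propagation and the same energy estimate, the translates $\tilde\phi(t+\cdot\,,\tilde y(t)+\cdot)$ converge to the kink of speed $\tilde v_\pm$ in the energy norm on every bounded spacelike segment. Undoing the Lorentz transformation, we obtain the conclusion for $\phi$, with $v_\pm=(v_0+\tilde v_\pm)/(1+v_0\tilde v_\pm)$.
\end{proof}

\end{document}
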